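\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\title{Poisson Multinomial Distributions in High Dimension:\\
Sample Complexity and an Optimal Central Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $(n,k)$-Poisson Multinomial Distribution (PMD) is the law of a sum of $n$ independent random standard basis vectors of $\R^k$. Diakonikolas, Kane and Stewart gave a learning algorithm and a central limit theorem (CLT) for PMDs, and asked for the correct dependence of each on the dimension $k$. We prove the following.

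\smallskip
{\bf Learning Theory.} For every sufficiently large constant $r$, PMDs can be learned to total variation distance $\eps$ from $\widetilde O\big((k^r+k^2\eps^{-2/r})/\eps^2\big)$ samples. A matching lower bound determines the sample complexity up to a factor $O(\log^2k)$ when $\eps=k^{-t}$, for every sufficiently large constant $t$. In particular, $\poly(k)/\eps^{2+\eta}$ samples suffice for each fixed $\eta>0$, while $\poly(k,\log(1/\eps))/\eps^2$ samples do not. Our learner is not computationally efficient.

\smallskip
{\bf Statistics.} A PMD whose covariance matrix has all nontrivial eigenvalues at least $\sigma$ is within total variation distance $O(\sqrt{k/\sigma})$ of a discretized Gaussian. The worst-case distance is $\Theta(\min\{1,\sqrt{k/\sigma}\})$ for all $k$ and $\sigma$. The previous bound was $O(k^{7/2}\sqrt{\log^3(\sigma)/\sigma})$.
\end{abstract}

\section{Introduction}

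\subsection{Background and Motivation}

A $k$-categorical random variable ($k$-CRV) is a random element of the standard basis $\{e_1,\dots,e_k\}$ of $\R^k$. An $(n,k)$-PMD is a sum of $n$ independent $k$-CRVs, which need not be identically distributed. Such sums describe histograms of independent observations, and they arise in learning, property testing and anonymous games~\cite{VV10,DKT15,DDKT16,DKS16}.

Diakonikolas, Kane and Stewart~\cite{DKS16} showed that $O(k^{4k}\log^{2k}(k/\eps)/\eps^2)$ samples suffice to learn a PMD, and proved a CLT whose error does not depend on $n$. Both bounds are nearly optimal for fixed $k$. We study two questions that they left open.
\begin{enumerate}
\item How many samples are needed to learn a PMD when $k$ is large?
\item What is the optimal dependence on $k$ in the CLT?
\end{enumerate}

\subsection{Our Results}

\paragraph{Distribution Learning.}
Let $N(k,\eps)$ be the least number of samples that suffices, for every $n$, to learn an unknown $(n,k)$-PMD to total variation distance $\eps$ with probability $9/10$.

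\begin{theorem}[Sample Complexity of PMDs]\label{thm:learn}
There is an absolute constant $r_0$ such that the following holds for each integer $r\ge r_0$. For all $k\ge2$ and $0<\eps<1/2$,
\[
N(k,\eps)=O_r\left(\frac{k^r+k^2\eps^{-2/r}}{\eps^2}\,\log(k/\eps)\right).
\]
Moreover, if $k^{-\binom r2}\le\eps\le k^{-\binom{r-1}2}$, then
\[
N(k,\eps)=\Omega_r\left(\frac{k^r+k^2\eps^{-2/r}}{\eps^2\log k}\right).
\]
\end{theorem}

The ranges in the lower bound are consecutive. Hence, for every sufficiently large constant $t$ and $\eps=k^{-t}$,
\[
N(k,\eps)=\widetilde\Theta\big(k^{\varphi(t)}/\eps^2\big),\qquad
\varphi(t)=\min_{r\in\Z_{\ge1}}\max\{r,\,2+2t/r\}=\sqrt{2t}+O(1).
\]
Since $\varphi$ is unbounded, no bound of the form $\poly(k,\log(1/\eps))/\eps^2$ can hold. Theorem~\ref{thm:learn} concerns samples only. Our learner searches an exponentially long list, and does not improve the running time of~\cite{DKS16}.

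\paragraph{Statistics.}
Two discretizations of a Gaussian appear in the literature. In both we discard the last coordinate of the PMD, which the others determine. The \emph{rounded Gaussian} of~\cite{VV10} rounds a Gaussian vector to the nearest point of $\Z^{k-1}$. The \emph{discrete Gaussian} of~\cite{DKS16} gives each lattice point mass proportional to a Gaussian density.

\begin{theorem}[Optimal CLT for PMDs]\label{thm:clt}
Let $X$ be an $(n,k)$-PMD whose covariance matrix has all eigenvalues at least $\sigma$ on $\mathbf 1^\perp$. Let $G$ be either discretization of the Gaussian with the mean and covariance of $X$. Then
\[
\dtv(X,G)=O\big(\sqrt{k/\sigma}\big).
\]
Conversely, for all $k\ge2$ and $\sigma>0$, some such $X$ is at distance $\Omega(\min\{1,\sqrt{k/\sigma}\})$ from $G$, and also from every other discrete Gaussian.
\end{theorem}

\subsection{Our Approach and Techniques}

\paragraph{Upper Bound.}
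As in~\cite{DKS16}, we describe a few exceptional CRVs individually, and describe the others through the logarithm of their generating function. Fourier inversion loses a factor exponential in $k$, so we compare two PMDs directly in $L_1$. We exchange their CRVs one at a time, in an order supplied by the Steinitz lemma. The remaining error is measured in a Hilbert norm built from effective resistances. With $\sigma\approx\eps^{-2/r}$, the description has three parts: $O(k\sigma)$ exceptional CRVs, $O(k^r)$ low-order moments, and a sparse approximation, with $O(k^2\sigma)$ terms, of the next few orders.

\paragraph{Lower Bound.}
Each CRV in our construction has $r$ large parameters, which identify it, and $\Theta(k)$ small parameters, which carry one bit each. By the pigeonhole principle, many choices of the bits share all moments of degree at most $r$. We show that these choices are hard to tell apart, and use the CLT to show that they are well separated.

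\paragraph{Central Limit Theorem.}
The main step is a dimension-free bound on the discrete gradient of a bounded function convolved with a PMD. It comes from exchanging the role of a shift with that of a summand, and then applying Bessel's inequality. The bound holds for vector-valued functions, so it can be iterated to control higher derivatives in Hilbert--Schmidt norm. A standard interpolation then finishes the proof.

\subsection{Related and Prior Work}

Daskalakis, Kamath and Tzamos~\cite{DKT15} proved $N(k,\eps)\le\min\{O(k^{5k}\log^{k+2}(1/\eps)/\eps^2),\poly(k/\eps)\}$, also by an inefficient algorithm. We use their structure theorem, and their plan of enumerating Gaussians near an empirical estimate, to remove the dependence on $n$. The algorithms of~\cite{DKS16,DDKT16} are efficient for fixed $k$, but their sample size is exponential in $k$. The lower bound recorded in~\cite{DKT15,DKS16} is $\Omega(k/\eps^2)$.

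Valiant and Valiant~\cite{VV10} proved a CLT with error $O(k^{4/3}\sigma^{-1/6}\log^{2/3}n)$. The dependence on $n$ was removed in~\cite{DDKT16}, with error $O(k^{7/2}\sigma^{-1/20})$, and in~\cite{DKS16}, with error $O(k^{7/2}\sqrt{\log^3(\sigma)/\sigma})$. In~\cite{VV10,DDKT16}, the variance parameter refers to the first $k-1$ coordinates. By eigenvalue interlacing, Theorem~\ref{thm:clt} applies under that hypothesis too. For multinomial distributions with comparable cell probabilities, the rate $\sqrt{k/\sigma}$ was known~\cite{Oui21}, following work of Carter~\cite{Car02}. Barbour, Luczak and Xia~\cite{BLX18} treat more general lattice sums. For smooth test functions, rates of this order follow from Wasserstein CLTs such as those of~\cite{Bon20}. Our contribution is the passage to total variation.

The open question of~\cite{DKS16} on an FPTAS for anonymous games has recently received conditional negative answers~\cite{Liu26,Che26}.

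\subsection{Organization}
Section~\ref{sec:learn} proves Theorem~\ref{thm:learn}. Section~\ref{sec:clt}, which does not depend on Section~\ref{sec:learn}, proves Theorem~\ref{thm:clt}.

\section{Preliminaries}

\paragraph{Notation.}
We identify a summable signed measure $g$ on $\Z^k$ with $\sum_u g_uz^u$. Thus products are convolutions, and $\|g\|_1=\sum_u|g_u|$. For a PMD $X=\sum_iX_i$, let $p_{ia}=\Pr[X_i=e_a]$. Its \emph{pair weights} are $W_{ab}=\sum_ip_{ia}p_{ib}$ for $a\ne b$. Its covariance matrix is the Laplacian $\sum_{a<b}W_{ab}(e_a-e_b)(e_a-e_b)^T$.

Put $\omega_{ab}=z_b/z_a-1$. After choosing a coordinate $a$ as the \emph{base} of the $i$th CRV, we can write its law as $z_a(1+\ell_i)$, where
\begin{equation}\label{eq:ell}
\ell_i=\sum_{b\ne a}p_{ib}\,\omega_{ab}.
\end{equation}
We write $\log_M(1+x)$ and $\exp_M(x)$ for the Taylor polynomials of degree $M$. A Euclidean norm $|\cdot|$ is extended to tensors as the Hilbert--Schmidt norm. The notation $A\lesssim B$ means $A=O(B)$, and $A\asymp B$ means $A=\Theta(B)$.

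\paragraph{Known Tools.}

\begin{fact}[Steinitz Lemma~\cite{GS80}]\label{f:steinitz}
Vectors of norm at most $\delta$ that sum to zero in a $D$-dimensional normed space can be ordered so that every partial sum has norm at most $D\delta$.
\end{fact}

\begin{fact}[Maurey's Lemma~\cite{Pis81}]\label{f:maurey}
For $u_1,\dots,u_L$ in a Hilbert space, the set $\{\sum_jc_ju_j:\sum_j|c_j|\|u_j\|\le\Lambda\}$ is covered by $(2L+1)^{\lceil\Lambda^2/\delta^2\rceil}$ balls of radius $\delta$.
\end{fact}

\begin{fact}[Hypothesis Selection~\cite{DL01}]\label{f:select}
Given $L\ge2$ distributions, one of which is $O(\eps)$-close to $P$, one can select an $O(\eps)$-close one with probability $0.99$ from $O(\log(L)/\eps^2)$ samples of $P$.
\end{fact}

\begin{fact}[{\cite[Theorem 5]{DKT15}}]\label{f:dkt}
Every $(n,k)$-PMD is $\delta$-close to an independent sum $Y+Z$ of the following form. The vector $Y$ is a PMD with at most $n_0=(k/\delta)^{O(1)}$ summands. The coordinates are partitioned into blocks, each with one pivot. The block sums of $Z$ are deterministic, and its non-pivot coordinates are the rounding of a Gaussian with covariance $\succeq I$.
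\end{fact}

\begin{fact}[Matrix Chernoff Bound~\cite{Tro12}]\label{f:chernoff}
If independent positive semidefinite $d\times d$ matrices have norm at most $\rho$ and their sum has expectation $mI$, then the sum is $\succeq mI/2$ except with probability $de^{-m/(8\rho)}$.
\end{fact}

\begin{fact}[Hypercontractivity~\cite{MOO10}]\label{f:hyper}
A multilinear polynomial $F$ of bounded degree in independent centered variables of bounded kurtosis satisfies $\E F^4\lesssim(\E F^2)^2$.
\end{fact}

\section{The Sample Complexity of Learning PMDs}\label{sec:learn}

Sections~\ref{sec:replace} and~\ref{sec:smooth} develop two analytic lemmas. We use them to construct a cover in Section~\ref{sec:cover}, and obtain the learner in Section~\ref{sec:alg}. The lower bound is in Section~\ref{sec:lb}.

Our estimates involve a parameter $\sigma\ge k^{r_0-3}$, which is sufficiently large in terms of $r$. In Sections~\ref{sec:replace}--\ref{sec:cover}, the number of CRVs is at most $\sigma^{O(1)}$. Implied constants may depend on $r$ and on auxiliary constants $A,M$, which are ultimately chosen in terms of $r$. In contrast, $\poly(k)$ denotes a power of $k$ with an \emph{absolute} exponent. We take $r_0$ large enough that each such power is at most $\sigma^{1/100}$.

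\subsection{A Replacement Lemma}\label{sec:replace}

\begin{definition}
A Laurent polynomial $g$ is \emph{tame} if $\|g\|_1\le\sigma^{O(1)}$ and all its exponents have $\|u\|_1=O(1)$. Let $\mathcal A$ be a unital algebra of Laurent polynomials with a submultiplicative norm $\|\cdot\|_*$. A distribution $Q$ \emph{smooths} $\mathcal A$ if, for every constant $A$ and every tame $g\in\mathcal A$,
\[
\|Qg\|_1\lesssim\|g\|_*+\sigma^{-A}.
\]
The implied constant may depend on $A$ and on the constants in the definition of tameness.
\end{definition}

The next lemma shows that, after smoothing, the formal identity $H'=H\exp(\log H'-\log H)$ can be truncated at constant order.

\begin{lemma}\label{lem:replace}
Suppose that $Q$ smooths $\mathcal A$. Let $\ell_i,\ell_i'\in\mathcal A$, $i\in[n]$, have the form~\eqref{eq:ell} and norms $O(\sigma^{-1/2})$, with $\sum_i(\|\ell_i\|_*^2+\|\ell_i'\|_*^2)\lesssim k$. Put
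\[
H=\prod_i(1+\ell_i),\qquad H'=\prod_i(1+\ell_i'),\qquad \Delta_m=\sum_i\big((\ell_i')^m-\ell_i^m\big),
\]
and assume that $\Delta_1=\Delta_2=0$. For every constant $A$ and every sufficiently large constant $M$,
\[
\|Q(H'-H-H\Phi)\|_1\lesssim\sigma^{-A},\quad\text{where}\quad
S=\sum_{m=1}^M\frac{(-1)^{m-1}}m\Delta_m,\quad\Phi=\exp_M(S)-1.
\]
\end{lemma}

\begin{proof}
Let $s_i=\log_M(1+\ell_i')-\log_M(1+\ell_i)$. The parts of the $s_i$ of degree at most two in $\ell_i,\ell_i'$ sum to zero and have norm $O(\sigma^{-1/2})$. They lie in the span of the $\omega_{ab}$ and $\omega_{ab}\omega_{ac}$, which has dimension at most $2k^3$. Order the indices by Fact~\ref{f:steinitz}. The other parts have total norm $O(k\sigma^{-1/2})$. Hence every sum $S_j=\sum_{i>j}s_i$ satisfies $\|S_j\|_*\lesssim k^3\sigma^{-1/2}\le\sigma^{-1/4}$.

Define
\[
G_j=\exp_M(S_j)\prod_{i\le j}(1+\ell_i')\prod_{i>j}(1+\ell_i).
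\]
Then $G_0=H+H\Phi$ and $G_n=H'$. The difference $G_j-G_{j-1}$ is a probability distribution times the tame polynomial
\[
g_j=(1+\ell_j')\exp_M(S_j)-(1+\ell_j)\exp_M(S_j+s_j).
\]
Without the truncations this expression vanishes identically. So, as a polynomial in the three variables $\ell_j,\ell_j',S_j$, it has no term of degree at most $M$. Thus $\|g_j\|_*\lesssim\sigma^{-M/4}$. Since $Q$ smooths $\mathcal A$ and $n\le\sigma^{O(1)}$, we get $\sum_j\|Qg_j\|_1\lesssim\sigma^{-A}$ for large $M$.
\end{proof}

\subsection{Smoothing in the Resistance Norm}\label{sec:smooth}

Fix pair weights $W$ and let $\tau=\sigma^{1/8}$. A pair is \emph{strong} if $W_{ab}\ge\tau$, and \emph{weak} otherwise. Orient each strong pair $e=(a,b)$ and put $v_e=e_b-e_a$. On $V=\mathrm{span}\{v_e\}$ define $|v|^2=v^TL^+v$, where $L=\sum_eW_ev_ev_e^T$. The electrical flow $\phi_e(v)=W_ev_e^TL^+v$ has the standard properties
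\begin{equation}\label{eq:flow}
\sum_e\phi_e(v)v_e=v,\qquad\sum_e\frac{\phi_e(v)^2}{W_e}=|v|^2,\qquad|\phi_e(v)|\le\|v\|_1.
\end{equation}
We also have
\begin{equation}\label{eq:foster}
|v_e|^2\le1/W_e,\qquad\sum_eW_e|v_e|^2=\dim V\le k.
\end{equation}

Choose a root in each connected component of the graph of strong pairs. Every $u\in\Z^k$ is uniquely $\gamma+\bar u$, where $\gamma\in\Z^k$ is supported on the roots and $\bar u\in V$. Note that $\|\gamma\|_1\le\|u\|_1$. The substitution $z^u=y^\gamma e^{\langle\bar u,\theta\rangle}$ turns a Laurent polynomial into a series $g=\sum_{\gamma,j}y^\gamma\langle g_{\gamma,j},\theta^{\otimes j}\rangle$, with symmetric tensors $g_{\gamma,j}\in V^{\otimes j}$. For such series, set
\[
\|g\|_*=\sum_{\gamma,j}k^{\|\gamma\|_1}|g_{\gamma,j}|,\qquad
\|g\|_{\mathcal H}^2=\sum_{\gamma,j}k^{2\|\gamma\|_1}|g_{\gamma,j}|^2.
\]
The first norm is submultiplicative. The second is a Hilbert norm, and $\|g\|_{\mathcal H}\le\|g\|_*$.

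\begin{lemma}\label{lem:smooth}
Let $Q$ be a PMD whose weight on each strong pair $e$ is at least $W_e/3$. For every constant $A$ and every tame $g$, we have $\|Qg\|_1\lesssim\|g\|_{\mathcal H}+\sigma^{-A}$.
\end{lemma}

\begin{proof}
Let $M$ be a large constant. Errors of size $\sigma^{O(1)}e^{-\Omega(\tau)}$ will be ignored.

A CRV can be sampled by drawing two independent copies and choosing one with a fair coin. The number of CRVs of $Q$ whose copies are the endpoints of $e$ is a sum of independent indicators with mean at least $2W_e/3$. Except with probability $k^2e^{-\Omega(\tau)}$, it is at least $W_e/2$ for every strong $e$. Conditioning on the copies, we may therefore replace $Q$ by $B^M$, where
\[
B=\prod_e\Big(\frac{1+z^{v_e}}2\Big)^{N_e},\qquad N_e=\lfloor W_e/(2M)\rfloor.
\]
At most $(2k)^i\le k^{2i}$ vectors $\gamma$ have $\|\gamma\|_1=i$, and only $i=O(1)$ occurs in $g$. By Cauchy--Schwarz, it suffices to treat a single $\gamma$, which we translate to $0$, and to prove
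\[
\|B^Mg\|_1\lesssim\sum_{j<M}|g_{0,j}|+\sigma^{-A}.
\]

Put $w_e=z^{v_e}-1$ and $\Theta_e=\log_M(1+w_e)$. Define
\[
g^\circ=\sum_{j<M}\ \sum_{e_1,\dots,e_j}c_{e_1\dots e_j}\Theta_{e_1}\cdots\Theta_{e_j},\qquad
c_{e_1\dots e_j}=\frac1{j!}\sum_ug_u\prod_{s=1}^j\phi_{e_s}(u),
\]
where $e_1,\dots,e_j$ now range over strong pairs. By~\eqref{eq:flow}, $\|g^\circ\|_1\lesssim k^{2M}\|g\|_1$, and $g$ and $g^\circ$ have the same terms of degree less than $M$ in $\theta$.

We first bound $B^Mg^\circ$. The mass function $\beta$ of $\mathrm{Bin}(N,1/2)$ satisfies
\[
\beta(x-i)/\beta(x)=1+O\big((|x-N/2|+1)/N\big)\qquad(0\le i\le M,\ N/4\le x\le3N/4),
\]
and it has exponentially small mass outside this range. The coefficients of $\Theta_e$ sum to zero. So, up to an exponentially small error, convolving the $e$th binomial with $\Theta_e$ multiplies its mass function by a function $\psi_e$ of mean zero and variance $O(1/W_e)$.

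Realize $B^j$ using independent binomials $\xi_{s,e}$, $s\le j$. Then $B^j\Theta_{e_1}\cdots\Theta_{e_j}$ is the image of their joint law weighted by $\prod_s\psi_{e_s}(\xi_{s,e_s})$. These weights are orthogonal for distinct tuples. The $j$th part of $B^Mg^\circ$ thus has $L_1$-norm
\[
\lesssim\Big(\sum_{e_1,\dots,e_j}\frac{c_{e_1\dots e_j}^2}{W_{e_1}\cdots W_{e_j}}\Big)^{1/2}=|g_{0,j}|,
\]
where the equality uses the isometry in~\eqref{eq:flow}.

Now let $h=g-g^\circ$. The edges of a spanning forest form a basis of $V\cap\Z^k$, in which the exponents of $h$ have bounded coordinates. After multiplication by a monomial, $h$ is a polynomial of degree $O(k)$ in the forest variables $1+w_e$. Apply the identity $\prod_s(1+x_s)=1+\sum_sx_s\prod_{s'>s}(1+x_{s'})$ recursively, $M$ times. Each monomial becomes a polynomial of degree less than $M$ in the $w_e$, plus $O(k^M)$ terms $z^uw_{e_1}\cdots w_{e_M}$. The low-degree parts cancel, because $h$ vanishes to order $M$ at $w=0$. Since $\|Bw_e\|_1\lesssim\tau^{-1/2}$, we obtain
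\[
\|B^Mh\|_1\lesssim\|g\|_1\,(k^3\tau^{-1/2})^M\lesssim\sigma^{-A}
\]
for large enough $M$.
\end{proof}

\subsection{Construction of a Cover}\label{sec:cover}

\begin{proposition}\label{prop:cover}
If $\sigma\ge k^{r-2}$ and $n\le\sigma^{O(1)}$, then the $(n,k)$-PMDs have an $O(\sigma^{-r/2})$-cover in total variation distance of size $\exp(O(k^2\sigma\log\sigma))$.
\end{proposition}

\begin{proof}
At a cost of $O(\sigma^{-r})$ in distance, assume that all parameters are multiples of $1/\lceil nk\sigma^r\rceil$. We assign to each such PMD a signature of $O(k^2\sigma\log\sigma)$ bits, and show that PMDs with the same signature are $O(\sigma^{-r/2})$-close.

The signature begins with the weights $W$. These determine the norms of Section~\ref{sec:smooth}. Call a strong pair \emph{heavy} if $W_{ab}\ge\sqrt\sigma$. Let $\rho_{ab}=\|\omega_{ab}\|_*$. For a strong pair, put $\theta_{ab}=\langle e_b-e_a,\theta\rangle$. Then $\omega_{ab}=e^{\theta_{ab}}-1$, so
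\begin{equation}\label{eq:rho}
\rho_{ab}\asymp|e_b-e_a|\le W_{ab}^{-1/2},\qquad\|\omega_{ab}-\theta_{ab}\|_*\lesssim\rho_{ab}^2.
\end{equation}
For every pair we have $\rho_{ab}\lesssim k^2$, since each $e_a$ is within $k/\sqrt\tau\le1$ of its root.

\medskip\noindent\emph{Bases and exceptional CRVs.}
Let $\lambda_i(a)=\sum_{b:\,ab\text{ strong}}p_{ib}\rho_{ab}^2$ and $\lambda_i=\sum_ap_{ia}\lambda_i(a)$. By~\eqref{eq:foster}, $\sum_i\lambda_i\lesssim k$. Choose the base $a$ of the $i$th CRV so that $p_{ia}\ge1/(2k)$ and $\lambda_i(a)\le2\lambda_i$. A random $a\sim p_i$ violates each condition with probability less than $1/2$, so such a base exists.

Call the CRV \emph{exceptional} if $\lambda_i>1/\sigma$, or if $p_{ib}p_{ic}>kW_{bc}/\sigma$ for some $b\ne c$. Call it \emph{ordinary} otherwise. There are $O(k\sigma)$ exceptional CRVs.

For an ordinary CRV with base $a$, let $x_i=\sum_{b\ne a}p_{ib}\rho_{ab}$, so that $\|\ell_i\|_*\le x_i$. Let $x_i'$ be the part of this sum over pairs that are not heavy, and let $\eta_i=\sum_{b:\,ab\text{ weak}}p_{ib}$. We have $p_{ib}\le2kp_{ia}p_{ib}\le2k^2W_{ab}/\sigma$. Therefore
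\begin{equation}\label{eq:tails}
x_i'\lesssim\poly(k)\,\sigma^{-3/4},\qquad\sum_i\eta_i\le2k^3\sigma^{1/8}.
\end{equation}
Strong pairs contribute at most $\sqrt{2\lambda_i}$ to $x_i$, by Cauchy--Schwarz. Weak pairs contribute at most $\min\{x_i',O(k^2\eta_i)\}$. Hence
\begin{equation}\label{eq:x}
x_i\lesssim\sigma^{-1/2},\qquad\sum_ix_i^m\lesssim k\sigma^{-(m-2)/2}\quad\text{for each constant }m\ge2.
\end{equation}

\medskip\noindent\emph{The signature.}
Split the CRVs into two halves, each with weight at least $W_e/3$ on every strong pair. A random split works, by the Chernoff bound. Fix a half; sums over $i$ now range over its ordinary CRVs. For $J=(a;b_1,\dots,b_m)$ with all $b_s\ne a$, put $|J|=m$ and
\[
T_J=\sum_{i\text{ with base }a}\ \prod_sp_{ib_s},\qquad\omega_J=\prod_s\omega_{ab_s}.
\]
Thus $\sum_i\ell_i^m=\sum_{|J|=m}T_J\omega_J$. For each half we record:
\begin{enumerate}
\item the parameters of its exceptional CRVs;
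\item the numbers $T_J$ for $0\le|J|\le r-1$;
\item a ball from Claim~\ref{clm:balls} below that contains $R=\sum_{m=r}^{r+2}\frac{(-1)^{m-1}}m\sum_i\ell_i^m$.
\end{enumerate}
The first two items take $O(k^2\sigma\log\sigma)$ bits, since $k^r\le k^2\sigma$.

\begin{claim}\label{clm:balls}
Given $W$, the possible values of $R$ are covered by $\exp(O(k^2\sigma\log\sigma))$ balls of radius $\sigma^{-r/2}$ in $\|\cdot\|_{\mathcal H}$.
\end{claim}

\begin{proof}
We define series $\widetilde\omega_J$, which depend only on $W$ and span a space of dimension $O(k^r)$, such that
\begin{equation}\label{eq:nuclear}
\sum_{r\le|J|\le r+2}T_J\|\omega_J-\widetilde\omega_J\|_*\lesssim k\sigma^{-(r-1)/2}.
\end{equation}
For $|J|>r$, take $\widetilde\omega_J=0$ and use~\eqref{eq:x}. For $|J|=r$ there are three cases.

(a) \emph{All pairs $ab_s$ are strong.} Take $\widetilde\omega_J=\prod_s\theta_{ab_s}$. These are forms of degree $r$ in $\theta$, so they span at most $k^r$ dimensions. By~\eqref{eq:rho}, the contribution to~\eqref{eq:nuclear} is $\lesssim\sum_i\lambda_ix_i^{r-1}\lesssim k\sigma^{-(r-1)/2}$.

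(b) \emph{One pair, say $ab_1$, is weak and all others are heavy.} Let $C$ be the component of $a$ in the graph of heavy pairs, and let $o$ be its least element. Take $\widetilde\omega_J=\omega_{ob_1}\prod_{s\ge2}\theta_{ab_s}$. These span at most $\sum_Ck|C|^{r-1}\le k^r$ dimensions. Since $|e_a-e_o|\le k\sigma^{-1/4}$,
\[
\|\omega_{ab_1}-\omega_{ob_1}\|_*=\|(1+\omega_{ab_1})\,\omega_{oa}\|_*\lesssim k^3\sigma^{-1/4}.
\]
Replacing a heavy factor $\omega_{ab}$ by $\theta_{ab}$ has relative error $O(\sigma^{-1/4})$. So the contribution is
\[
\lesssim\poly(k)\,\sigma^{-1/4}\sum_i\eta_ix_i^{r-1}\lesssim\poly(k)\,\sigma^{-1/8}\sigma^{-(r-1)/2}.
\]

(c) \emph{One pair is weak and another is not heavy.} Take $\widetilde\omega_J=0$. By~\eqref{eq:tails}, the contribution is
\[
\lesssim\sum_ik^2\eta_i\,x_i'\,x_i^{r-2}\lesssim\poly(k)\,\sigma^{-1/8}\sigma^{-(r-1)/2}.
\]

This proves~\eqref{eq:nuclear}. The part of $R$ formed from the $\widetilde\omega_J$ has norm at most $\sigma^{O(1)}$. By a volume bound, it is covered by $\exp(O(k^r\log\sigma))$ balls of radius $\sigma^{-r/2}/2$. For the other part, apply Fact~\ref{f:maurey} with $L=O(k^{r+3})$, $\Lambda=O(k\sigma^{-(r-1)/2})$ and $\delta=\sigma^{-r/2}/2$. Here $\Lambda^2/\delta^2=O(k^2\sigma)$, as required.
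\end{proof}

\noindent\emph{Equal signatures imply closeness.}
Take two PMDs with the same signature. Apply Lemma~\ref{lem:replace} to the ordinary CRVs in their first halves, with $Q$ the second half of the first PMD. Its hypotheses follow from Lemma~\ref{lem:smooth}, \eqref{eq:x} and item 2. The products of the base monomials $z_a$ agree, by item 2 with $|J|=0$.

We have $\Delta_m=0$ for $m<r$, so $\|S\|_*\lesssim k\sigma^{-(r-2)/2}$. Item 3 and~\eqref{eq:x} give $\|S\|_{\mathcal H}\lesssim\sigma^{-r/2}+k\sigma^{-(r+1)/2}$. Thus
\[
\|\Phi\|_{\mathcal H}\lesssim\|S\|_{\mathcal H}+\|S\|_*^2\lesssim\sigma^{-r/2}.
\]
By Lemma~\ref{lem:smooth}, $\|Q\Phi\|_1\lesssim\sigma^{-r/2}$. Exchanging the first halves therefore moves the PMD by $O(\sigma^{-r/2})$. The same argument exchanges the second halves, with the new first half as $Q$.
\end{proof}

\subsection{The Learning Algorithm}\label{sec:alg}

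We now prove the upper bound in Theorem~\ref{thm:learn}. It suffices to achieve error $O(\eps)$. Let $m=\Theta(k)$, with a large constant. Apply Fact~\ref{f:dkt} with $\delta=\eps/(300m)$, and put $b=n_0+k$. Let $\sigma=\max\{k^{r-2},C_r\eps^{-2/r}\}$ with $C_r$ large, so that $n_0\le\sigma^{O(1)}$.

\begin{enumerate}
\item Draw $2m+1$ samples. Enumerate the blocks, the pivots, and all block sums of $Z$ within $n_0$ of those of the first sample.
\item For each choice, let $x_0,\dots,x_{2m}$ be the non-pivot parts of the samples, and set
\[
\widehat\Gamma=b^2I+\frac1m\sum_{j=1}^m(x_{2j}-x_{2j-1})(x_{2j}-x_{2j-1})^T.
\]
In the coordinates $\widehat\Gamma^{-1/2}(x-x_0)$, enumerate an $\eps$-cover of the Gaussians with mean of length $O(\sqrt k)$ and covariance between $\Omega(b^{-2})I$ and $O(1)I$.
\item Convolve each resulting candidate for $Z$ with each element of the covers from Proposition~\ref{prop:cover}, for all orders at most $n_0$. Select from this list with fresh samples, using Fact~\ref{f:select}.
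\end{enumerate}

With probability $0.99$, the first $2m+1$ samples coincide with independent samples of $Y+Z$ under a suitable coupling. Then $\|x_j-G_j\|_2\le b$, for independent copies $G_j$ of the Gaussian in Fact~\ref{f:dkt}. Let $\Gamma\succeq I$ be its covariance. By standard Gaussian concentration, with probability $0.99$ we have
\[
\Gamma\preceq\frac1m\sum_j(G_{2j}-G_{2j-1})(G_{2j}-G_{2j-1})^T\preceq4\Gamma,\qquad\|\Gamma^{-1/2}(G_0-\E G_0)\|_2\lesssim\sqrt k.
\]
It follows that $\Omega(1)\Gamma\preceq\widehat\Gamma\preceq O(b^2)\Gamma$, and that the Gaussian lies in the range covered in Step~2. So the list contains a distribution $O(\eps)$-close to the target.

A grid on the parameters gives a cover of size $(k/\eps)^{O(k^2)}$ in Step~2. The whole list thus has size $\exp(O(k^2\sigma\log(k/\eps)))$, and Fact~\ref{f:select} gives the claimed sample size. \qed

\subsection{Sample Complexity Lower Bound}\label{sec:lb}

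We may assume that $k$ is large in terms of $r$, since otherwise the claimed bound is a constant. Let $d=\lfloor(k-1)/2\rfloor$. We use only $2d+1$ coordinates.

\begin{proposition}\label{prop:lb}
For each $r\ge r_0-1$ there are $c,C>0$ with the following property. Suppose that $Ck^{r-1}\log k\le n\le\binom dr$ and $\sigma\ge n/d$. Put $\delta=(n/d)^{1/2}\sigma^{-(r+1)/2}$. Then $N(k,c\delta)\gtrsim nd/\delta^2$.
\end{proposition}

We first deduce the lower bound in Theorem~\ref{thm:learn}. Use the proposition with $s\in\{r-1,r\}$ in place of $r$, and with $n=\min\{\binom ds,\lfloor d(c/\eps)^{2/s}\rfloor\}$. Define $\sigma$ by $c\delta=\eps$. Then $\sigma^{s+1}=(n/d)(c/\eps)^2\ge(n/d)^{s+1}$, as required. For $s=r-1$, the range of $\eps$ gives $n\asymp k^{r-1}$, so $N(k,\eps)\gtrsim k^r/\eps^2$. For $s=r$ it gives $n\asymp k\eps^{-2/r}$. If $n\ge Ck^{r-1}\log k$, we obtain $N(k,\eps)\gtrsim k^2\eps^{-2/r}/\eps^2$. Otherwise $k^2\eps^{-2/r}\lesssim k^r\log k$, and the first bound suffices.

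\begin{proof}[Proof of Proposition~\ref{prop:lb}]
Choose a family $\mathcal I$ of $n$ distinct $r$-subsets of $[d]$. Let $\deg(T)$ be the number of its members that contain $T$. We require
\begin{equation}\label{eq:deg}
\max_a\deg(\{a\})\lesssim n/d,\qquad\sum_{|T|=i}\deg(T)^2\lesssim n+n^2/d^i\quad(0\le i\le r).
\end{equation}
A uniformly random family works. The first bound is a Chernoff bound, and the others hold in expectation.

Use the last coordinate as the base of every CRV and discard it. Put $w_a=z_a-1$. For $x\in\{0,1\}^{\mathcal I\times[d]}$, define
\[
\ell_I=\frac1{r+1}\Big(\sum_{a\in I}w_a+\frac1d\sum_{b\in[d]}x_{I,b}\,w_{d+b}\Big),\qquad H_x=\prod_{I\in\mathcal I}(1+\ell_I),\qquad P_x=Q^2H_x.
\]
Here $Q$ is the law of $2d$ independent Poisson variables of mean $\sigma$. It is a limit of PMDs, in total variation and in mean and covariance. Hence it suffices to prove the lower bound for the $P_x$, and the results of Section~\ref{sec:clt} apply to $QH_x$.

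For a polynomial $g=\sum_\alpha g_\alpha w^\alpha$, orthogonality of the Charlier polynomials shows that the density of $Qg$ with respect to $Q$ has second moment
\[
\|g\|_Q^2=\sum_\alpha\alpha!\,g_\alpha^2\,\sigma^{-|\alpha|}.
\]
So $Q$ smooths the algebra of polynomials with the norm $\sum_\alpha|g_\alpha|\sigma^{-|\alpha|/2}$. In this norm each $\ell_I$ has size at most $\sigma^{-1/2}$, and the squared sizes sum to at most $n/\sigma\le d$.

\medskip\noindent\emph{First step: matching the low moments.}
For $T,T'\subseteq[d]$, let $n_x(T,T')$ count the sets $I\supseteq T$ with $x_{I,b}=1$ for all $b\in T'$. The counts with $|T|+|T'|\le r$ take at most $(n+1)^{k^r}\le2^{nd/2}$ joint values, if $C$ is large. So at least $2^{nd/2}$ strings share all of them. Among these, greedily choose a set $\mathcal X$ of $2^{\Omega(nd)}$ strings with pairwise Hamming distance $\Omega(nd)$.

Fix distinct $x,x'\in\mathcal X$, and define $\Delta_m$ for $H_x,H_{x'}$ as in Lemma~\ref{lem:replace}. Consider a monomial $w^\alpha$ with supports $T,T'$ in the two groups of $d$ variables, and degree $j$ in the second group. Its coefficient in $\Delta_{|\alpha|}$ is a bounded multiple of $d^{-j}(n_{x'}(T,T')-n_x(T,T'))$. This is $O(d^{-j}\deg(T))$, and it vanishes unless $j\ge1$ and $|T|+j\ge r+1$.

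Thus $\Delta_m=0$ for $m\le r$. For constant $m>r$, there are $O(d^j)$ monomials with given $T$ and $j$. By~\eqref{eq:deg}, the squared coefficients of $\Delta_m$ sum to $O(n/d+n^2/d^{r+1})=O(n/d)$. Hence $\|\Delta_m\|_Q\lesssim\delta$. On polynomials of bounded degree, $\|\cdot\|_Q$ is submultiplicative up to a constant. So $\|\Phi\|_Q\lesssim\delta$ as well.

Let $\Psi$ be the density of $Q\Phi$ with respect to $Q$. Let $\xi\sim Q$ and $Y\sim QH_x$ be independent. Then $\E\Psi(\xi)=0$ and $\E\Psi(\xi)^2\lesssim\delta^2$. Lemma~\ref{lem:replace} gives
\begin{equation}\label{eq:nu}
\|P_{x'}-P_x-\nu\|_1\lesssim\sigma^{-2r},\qquad\text{where }\nu(u)=\E[\Psi(\xi)\mathbf 1_{\xi+Y=u}].
\end{equation}

\medskip\noindent\emph{Second step: separation.}
We show that $\dtv(P_x,P_{x'})\gtrsim\delta$. The covariance of $Y$ is at least $\sigma I$. It is at most the diagonal matrix of its means, which is $O(\sigma)I$ by~\eqref{eq:deg}. Apply~\eqref{eq:cont} from Section~\ref{sec:clt}, and add further Gaussian noise to make the covariance scalar. We obtain independent noise $U'$ such that $Y+U'$ is $O(\sqrt{k/\sigma})$-close to a Gaussian $Z$ with covariance $\Theta(\sigma)I$. We take $Z$ independent of $\xi$.

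Let $\mu=\E[\xi+Z]$, and define
\[
f(u)=\sum_{I,b}(x'_{I,b}-x_{I,b})\prod_{a\in I\cup\{d+b\}}(u_a-\mu_a).
\]
The coordinates of $\xi+Z$ are independent, so $\E f(\xi+Z)^2\asymp nd\,\sigma^{r+1}$. Let $F$ be $f$ normalized to have second moment $1$.

Writing $D^\alpha$ for forward differences, we have
\[
\E[\Psi(\xi)f(\xi+Z)]=\sum_\alpha\Phi_\alpha\,\E D^\alpha f(\xi+Z).
\]
Only $|\alpha|=r+1$ contributes. For the monomial $w_{d+b}\prod_{a\in I}w_a$, the coefficient $\Phi_\alpha$ equals $(-1)^rr!\,(r+1)^{-r-1}(x'_{I,b}-x_{I,b})/d$. The sum therefore has absolute value $\Theta(n)$, and $|\E[\Psi(\xi)F(\xi+Z)]|\asymp\delta$.

Let $F_t$ be $F$ clipped to $[-t,t]$. By Fact~\ref{f:hyper} and Cauchy--Schwarz, replacing $F$ by $F_t$ changes this expectation by $O(\delta/t)$. Replacing $Z$ by $Y+U'$ then changes it by $O(t\delta\sqrt{k/\sigma})$. So, for a large constant $t$, the bounded function $u\mapsto\E F_t(u+U')$ has integral of absolute value $\Omega(\delta)$ against $\nu$. The separation follows from~\eqref{eq:nu}.

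\medskip\noindent\emph{Third step: information.}
Keep $x$ fixed and let $x'$ vary over $\mathcal X\setminus\{x\}$. The density of $\nu$ with respect to $P_x$ is $\E[\Psi(\xi)\mid\xi+Y]$, which has second moment $O(\delta^2)$. Let $\widetilde P_{x'}$ be the positive part of $P_x+\nu$, normalized to have mass $1$. Then $\chi^2(\widetilde P_{x'}\|P_x)\lesssim\delta^2$, and $\dtv(\widetilde P_{x'},P_{x'})\lesssim\sigma^{-2r}$ by~\eqref{eq:nu}.

For uniform $x'$, a set of $N$ samples from $\widetilde P_{x'}$ thus has mutual information $O(N\delta^2)$ with $x'$. By Fano's inequality, $x'$ cannot be identified with probability $1/2$ when $N$ is a small constant times $nd/\delta^2$. Such $N$ is at most $\sigma^{r+2}$, so using $P_{x'}$ in place of $\widetilde P_{x'}$ changes this probability by $o(1)$. By the second step, a learner with error $c\delta$ would identify $x'$ with probability $9/10$. This proves the proposition.
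\end{proof}

\section{An Optimal Central Limit Theorem for PMDs}\label{sec:clt}

In this section all implied constants are absolute. We prove a discrete gradient bound, convert it to a bound on derivatives, and then interpolate between the PMD and the Gaussian.

We may assume that $\sigma\ge C_0k$ for a large constant $C_0$. Discard the last coordinate, so that $X\in\Z^d$ with $d=k-1$ and $e_k=0$. Let $\Gamma$ be the covariance of $X$, and equip $\R^d$ with the norm $|v|^2=v^T\Gamma^{-1}v$. For vectors $u_1,\dots,u_k$ in any Euclidean space, with average $\bar u$, the hypothesis says that
\begin{equation}\label{eq:gap}
\mathcal E(u):=\sum_{a<b}W_{ab}|u_a-u_b|^2\ge\sigma\sum_a|u_a-\bar u|^2.
\end{equation}
The quantity $|e_a-e_b|^2$ is the best constant in $|u_a-u_b|^2\le|e_a-e_b|^2\,\mathcal E(u)$. This and a trace computation give
\begin{equation}\label{eq:res}
|e_a-e_b|^2\le2/\sigma,\qquad\sum_{a<b}W_{ab}|e_a-e_b|^2=d.
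\end{equation}

In particular, $\Gamma^{-1/2}\mathrm{Cov}(X_i)\Gamma^{-1/2}$ has norm at most $1/\sigma$. By Fact~\ref{f:chernoff}, applied to a random partition, the CRVs can be split into $17$ groups, each with covariance at least $\Gamma/34$. We call the sum of a group a \emph{part}. Write $D_{ab}g(x)=g(x+e_a)-g(x+e_b)$. In the next two lemmas, $f$ is any measurable function from $\R^d$ to the unit ball of a Euclidean space.

\begin{lemma}\label{lem:grad}
Let $Y,Y'$ be two distinct parts and $g(x)=\E f(x+Y+Y')$. For every $x$,
\[
\sum_{a<b}W_{ab}|D_{ab}g(x)|^2\lesssim1.
\]
\end{lemma}

\begin{proof}
For a bounded function $h$, put $h_c(y)=h(y+e_c)$, $\bar h=\frac1k\sum_ch_c$ and $u_a=\E h_a(Y)$. For a summand $X_i$ of $Y$, let $\Pi_ih=\E[h(Y)\mid X_i]-\E h(Y)$. These projections are orthogonal, so $\sum_i\E|\Pi_ih|^2\le\E|h(Y)|^2$.

The shift $e_a$ and the value of $X_i$ enter $u_a$ symmetrically. Thus, when $p_{ia}>0$,
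\[
u_a=\sum_cp_{ic}\,\E h(Y-X_i+e_c+e_a)=\sum_cp_{ic}\,\E[h_c(Y)\mid X_i=e_a].
\]
Take the variance over $a\sim p_i$. By convexity,
\[
\sum_{a<b}p_{ia}p_{ib}|u_a-u_b|^2=\E\Big|\sum_cp_{ic}\Pi_ih_c\Big|^2\le2\,\E|\Pi_i\bar h|^2+2\sum_c\E|\Pi_i(h_c-\bar h)|^2.
\]
Summing over $i$ and using $\mathrm{Cov}(Y)\succeq\Gamma/34$, we obtain
\begin{equation}\label{eq:boot}
\mathcal E(u)\lesssim\E|\bar h(Y)|^2+\E\sum_c|h_c(Y)-\bar h(Y)|^2.
\end{equation}

If $|h|\le1$, the right side is $O(k)$. Use this crude bound first, for the part $Y'$ and translates of $f$. It shows that $h(y)=\E f(x+y+Y')$ satisfies $\mathcal E((h_c(y))_c)\lesssim k$ for every $y$. By~\eqref{eq:gap}, $\sum_c|h_c(y)-\bar h(y)|^2\lesssim k/\sigma\le1$. Now apply~\eqref{eq:boot} to this $h$ and the part $Y$.
\end{proof}

It follows that two parts give $\sup|D_{ab}g|\lesssim|e_a-e_b|$. Differences commute with convolution. So if $g$ is $f$ averaged over four parts, then
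\begin{equation}\label{eq:second}
\sup|D_{ck}D_{ab}g|\lesssim|e_a-e_b|\,\sigma^{-1/2}.
\end{equation}

Let $U_1$ have independent coordinates with density proportional to $(\sin(t/4)/t)^4$. This density is symmetric and has finite variance. Its Fourier transform is supported in $[-1,1]$.

\begin{lemma}\label{lem:deriv}
Let $Y$ be the sum of four parts and $g(x)=\E f(x+Y+U_1)$. Then $|\nabla g(x)|\lesssim1$ for all $x$, where the Hilbert--Schmidt norm is taken with respect to $|\cdot|$.
\end{lemma}

\begin{proof}
We have $|\nabla g|^2=\sum_{a<b}W_{ab}|\partial_{e_a-e_b}g|^2$. Fix $v=e_a-e_b$. Choose a Schwartz function $\kappa$ such that $\int\kappa(t)e^{its}dt=is/(e^{is}-1)$ on a neighborhood of $[-2,2]$. The spectrum of $g$ lies in $[-1,1]^d$, so
\[
\partial_vg(x)=\int\kappa(t)\big(g(x+tv+v)-g(x+tv)\big)\,dt.
\]
Hence $\sup|\partial_vg|\lesssim\sup|D_{ab}g|$, and the same holds for any bounded function with such a spectrum. Applying this twice and using~\eqref{eq:second} gives $\sup|\partial_{e_c}\partial_vg|\lesssim|v|\sigma^{-1/2}$ for all $c$. Since $D_{ab}g(x)=\int_0^1\partial_vg(x+te_a+(1-t)e_b)\,dt$, we get
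\[
|\partial_vg(x)-D_{ab}g(x)|\lesssim|v|\sigma^{-1/2}.
\]
Lemma~\ref{lem:grad} and~\eqref{eq:res} now give $|\nabla g|^2\lesssim1+d/\sigma\lesssim1$.
\end{proof}

The next lemma is a standard interpolation estimate. We include the proof to track the dimension.

\begin{lemma}\label{lem:interp}
Let $g:\R^d\to\R$ satisfy $\sup|\nabla^jg|\lesssim1$ for $0\le j\le4$. Let $Y$ be a sum of some of the $X_i$, and let $Z$ be Gaussian with the same mean and covariance. Then $|\E g(Y)-\E g(Z)|\lesssim\sqrt{k/\sigma}$.
\end{lemma}

\begin{proof}
Let $\xi_i=X_i-\E X_i$, and let $\zeta_i$ be independent centered Gaussians with the same covariances. We have $|\xi_i|^2\le2/\sigma$, $\sum_i\E|\xi_i|^2\le d$ and $\E|\zeta_i|^4\le3\E|\xi_i|^4$. For $Y_t=\E Y+\sum_i(\sqrt t\,\xi_i+\sqrt{1-t}\,\zeta_i)$,
\[
\frac{d}{dt}\E g(Y_t)=\frac12\sum_i\E\Big\langle\nabla g(Y_t),\frac{\xi_i}{\sqrt t}-\frac{\zeta_i}{\sqrt{1-t}}\Big\rangle.
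\]
Expand the $i$th gradient to second order around $Y_t^{(i)}$, the sum without its $i$th term. The terms of order zero and one have mean zero. The next term contributes $\frac{\sqrt t}4\langle\E\nabla^3g(Y_t^{(i)}),\E\xi_i^{\otimes3}\rangle$. The remainder is $O((t^{-1/2}+(1-t)^{-1/2})\E|\xi_i|^4)$. Replacing $Y_t^{(i)}$ by $Y_t$ costs a further $O(\E|\xi_i|^4)$. Integrating in $t$ gives
\[
|\E g(Y)-\E g(Z)|\lesssim\Big|\sum_i\E\xi_i^{\otimes3}\Big|+\sum_i\E|\xi_i|^4.
\]
The last sum is at most $2d/\sigma$. For a tensor $T$ of norm $1$, Cauchy--Schwarz and $\mathrm{Cov}(Y)\preceq\Gamma$ give
\[
\sum_i\E\,T[\xi_i,\xi_i,\xi_i]\le\Big(\sum_i\E|T[\xi_i,\cdot,\cdot]|^2\Big)^{1/2}\Big(\sum_i\E|\xi_i|^4\Big)^{1/2}\le\sqrt{2d/\sigma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:clt}]
Write $X=Y+Y'$, where $Y$ is the sum of $16$ parts. Let $U$ be the sum of four independent copies of $U_1$. For $f:\R^d\to[-1,1]$, apply Lemma~\ref{lem:deriv} four times, each time to the derivative obtained in the previous step. This shows that $x\mapsto\E f(x+Y+U)$ satisfies the hypothesis of Lemma~\ref{lem:interp}. So in $Y+Y'+U$ we may replace $Y'$ by its matching Gaussian $Z'$, at a cost of $O(\sqrt{k/\sigma})$ in total variation.

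Since $\mathrm{Cov}(Z')\succeq\Gamma/34$, orthogonality of the Hermite polynomials shows that $x\mapsto\E f(x+Z'+U)$ also satisfies that hypothesis. We may therefore replace $Y$ as well. Finally, let $Z\sim\mathcal N(\E X,\Gamma)$. By~\eqref{eq:res}, $\dtv(Z+U,Z)\le\E|U|\lesssim\sqrt{k/\sigma}$. Hence
\begin{equation}\label{eq:cont}
\dtv(X+U,Z)\lesssim\sqrt{k/\sigma}.
\end{equation}

Rounding $X+U$ gives $X+\sum_aR_ae_a$, where the $R_a$ are independent symmetric integers of bounded variance. For $g(x)=\E f(x+X)$ and an integer $j$, \eqref{eq:second} implies
\[
|g(x+je_a)+g(x-je_a)-2g(x)|\le j^2\sup|D_{ak}^2g|\lesssim j^2/\sigma.
\]
So each $R_a$ can be removed at a cost of $O(1/\sigma)$. This proves the bound for the rounded Gaussian.

It remains to compare the two discretizations. Let $\phi$ be the density of $Z$, and let $u$ be uniform on $[-1/2,1/2]^d$. By Jensen's inequality, the rounded Gaussian gives $x$ mass
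\[
\E\phi(x+u)\ge\phi(x)e^{-\E|u|^2/2}\ge(1-O(k/\sigma))\phi(x).
\]
By Poisson summation, $|\sum_{x\in\Z^d}\phi(x)-1|\le\sum_{m\in\Z^d\setminus\{0\}}e^{-2\pi^2m^T\Gamma m}$. Subtract from the entries of $(m,0)\in\Z^k$ their lower median, and call the result $\widetilde m$. This map is injective. A median is within one standard deviation of the mean, so~\eqref{eq:gap} gives $m^T\Gamma m\ge\sigma\|\widetilde m\|_2^2/2$. The sum is thus at most $(\sum_{j\in\Z}e^{-\pi^2\sigma j^2})^k-1\lesssim k/\sigma$. Hence the two discretizations are $O(k/\sigma)$-close.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:clt}]
Here $\sigma>0$ is arbitrary. Let $N=\lceil2\max\{\sigma,C_0k\}\rceil$, and let $X$ have $d$ independent $\mathrm{Bin}(3N,1/4)$ coordinates. This is a PMD satisfying the hypothesis. Let $P$ be its mass function, let $G$ be any discrete Gaussian, and put $\delta=\dtv(P,G)$.

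For $s\in[3]$, let $A_s^0,A_s^1$ be independent vectors with independent $\mathrm{Bin}(N,1/4)$ coordinates. Define
\[
\Xi=\sum_{y\in\{0,1\}^3}(-1)^{y_1+y_2+y_3}\log P(A_1^{y_1}+A_2^{y_2}+A_3^{y_3}).
\]
Then $\Xi=\sum_a\Xi_a$, with one independent symmetric term for each coordinate. Within $N/10$ of its mean, the logarithm of the $\mathrm{Bin}(3N,1/4)$ mass function has third difference $x^{-2}-(3N-x)^{-2}+O(N^{-3})\gtrsim N^{-2}$. With constant probability, the six variables in coordinate $a$ lie within $O(\sqrt N)$ of $N/4$ and the three differences $A^1_{s,a}-A^0_{s,a}$ exceed $\sqrt N$. In that event $|\Xi_a|\gtrsim N^{-1/2}$. So $\sum_a\Xi_a^2\gtrsim d/N$ with constant probability. Condition on the $|\Xi_a|$ and apply the Paley--Zygmund inequality to the signs. We get $|\Xi|\gtrsim\sqrt{d/N}$ with probability at least an absolute constant $\beta>0$.

Put $\alpha=\beta/16$. We may assume that $\delta\le\alpha/4$. Since $\E|G(X)/P(X)-1|\le2\delta$, we have $|\log G(X)-\log P(X)|\le4\delta/\alpha$ except with probability $\alpha$. Each of the eight points in $\Xi$ has law $P$, and the alternating sum annihilates the quadratic $\log G$. Hence $|\Xi|\le32\delta/\alpha$ except with probability $\beta/2$. It follows that $\delta\gtrsim\sqrt{d/N}$.

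The rounded Gaussian with matching parameters is $O(k/N)$-close to a discrete Gaussian. So it obeys the same bound when $C_0$ is large.
\end{proof}

\section{Conclusions and Open Problems}

We determined the optimal error in the CLT for PMDs, and their sample complexity up to logarithmic factors for all sufficiently small inverse-polynomial $\eps$. Two questions about learning remain.

\begin{itemize}
\item Does $N(k,k^{-t})=\widetilde\Theta(k^{\varphi(t)+2t})$ hold for every $t>0$? For small $t$, our bounds leave a gap polynomial in $k$.

\item Can PMDs be learned in time $\poly(k,1/\eps,\log n)$? Low-degree moments alone cannot achieve this, as the following example shows. Let $K\ge0$ be the Fej\'er--Korovkin kernel of degree $k-2$, which has mean $1$ and first Fourier coefficient $\cos(\pi/k)$. Let $p(\theta)_a=K(2\pi a/k-\theta)/k$. Consider the two PMDs with parameters $p(2\pi j/n)$ and $p(2\pi j/n+\pi/n)$, $j\in[n]$. A monomial of degree at most $n/k$ in $p(\theta)$ is a trigonometric polynomial of degree less than $n$. So the two PMDs have the same moments up to degree $n/k$. On the other hand, $\sum_ap(\theta)_ae^{2\pi ia/k}=\cos(\pi/k)e^{i\theta}$. At this frequency their Fourier transforms are negatives of each other and have modulus $\cos^n(\pi/k)$. Their total variation distance is therefore at least $1-5n/k^2$. Thus $\Omega(k)$ matching moments are compatible with distance $0.9$.
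\end{itemize}

\end{document}
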